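# Integrability of connections at 2-concave boundary points and on five-dimensional CR hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gong proved that a formally integrable connection has holomorphic frames, with a gain of half a derivative, at a $C^2$ boundary point that is strongly pseudoconvex or has three negative Levi eigenvalues. He asked whether two negative eigenvalues suffice. We prove that they do, and obtain a necessary and sufficient condition at all Levi-nondegenerate points. We also treat Lipschitz and degenerate boundaries. Finally, we prove that every smooth CR vector bundle on a strongly pseudoconvex hypersurface in $\mathbb C^3$ is locally trivial. This is the five-dimensional case left open by Webster.

## 1. Introduction

Let $\omega$ be a square matrix of locally bounded $(0,1)$-forms on an open set $M\subset\mathbb C^n$. It represents the $(0,1)$-part of a connection in a local trivialization. We call $\omega$ *integrable* if $\bar\partial\omega=\omega\wedge\omega$. A *frame* for $\omega$ is a continuous invertible matrix function $A$ with
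$$\bar\partial A+A\omega=0.\tag{1}$$
Both equations are meant in the sense of distributions.

Write $\Lambda^r$ for the Hölder–Zygmund class, with $\Lambda^\infty=C^\infty$. We say that $\omega$ is *of class $r$* if $\omega\in\Lambda^r$ when $0<r\le\infty$, and $\omega\in L^\infty$ when $r=0$. For $p\in\partial M$, "near $p$" means on $M\cap U$ for some neighborhood $U$ of $p$. Regularity near $p$ is meant up to the boundary.

### Previous results

The interior theorem is due to Koszul and Malgrange [KM]. The best boundary results known to us are the following.

* Gong [G] constructs frames in $\Lambda^{r+1/2}$ when $\partial M\in C^2$ and the Levi form has $n-1$ positive or at least three negative eigenvalues. For two negative eigenvalues he treats line bundles and poses the general case as an open question. He also asks about intersections of strongly pseudoconvex domains.
* For smooth weakly pseudoconvex boundaries and smooth $\omega$, Teleman [T1] deduces smooth frames from Catlin's theorem [C]. The recent papers [Fo, T2] on bundles of class $\Lambda^r$ concern strongly pseudoconvex boundaries.
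* Counterexamples on the concave side of the sphere in complex dimension two appear in [G, T1].
* On strongly pseudoconvex hypersurfaces of real dimension at least seven, CR vector bundles are locally trivial by Webster [W]. The regularity was improved in [MM, GW]. In dimension five the homotopy formula used in these papers does not exist [NR]. Gong and Webster [GW, I] record this case as unresolved, even for the Heisenberg group.

### New results

**Theorem A.** *Let $\partial M$ be $C^2$ near $p$, and let $0\le r\le\infty$. The following hold in every rank.*

1. *Suppose the Levi form at $p$ has at least two negative eigenvalues. Then every integrable $\omega$ of class $r$ has a frame in $\Lambda^{r+1/2}$ near $p$.*
2. *At every such point, and for every finite $r$, the exponent $r+1/2$ is optimal.*
3. *Suppose the Levi form at $p$ is nondegenerate with exactly one negative eigenvalue. Then some integrable $\omega\in C^\infty$ has no frame near $p$, not even an unbounded one.*

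Combined with the strongly pseudoconvex case of [G], this settles the problem at Levi-nondegenerate points: **the conclusion of Gong's theorem holds if and only if the number of negative eigenvalues is not one.**

**Theorem B.** *Let $S\subset\mathbb C^3$ be a smooth strongly pseudoconvex real hypersurface, not necessarily closed. Let $\omega$ be a smooth square matrix of tangential $(0,1)$-forms with $\bar\partial_b\omega=\omega\wedge\omega$. Near each point of $S$ there is a smooth invertible $A$ with $\bar\partial_bA+A\omega=0$.*

The hypersurface here is embedded. We make no claim about the embedding problem for abstract CR structures.

Theorem A(1) is a special case of the next result. For $n\ge3$ write $\zeta=(z,s)\in\mathbb C^2\times\mathbb C^{n-2}$ and $s=(x,y)$, where $x=\operatorname{Re}\zeta_n$ and $y\in\mathbb R^{2n-5}$.

**Theorem C.** *Near $0$ let $M=\{x<\phi(z,y)\}$. Assume that $\phi$ is Lipschitz, is convex in $z$, and satisfies $\phi(z,0)>0=\phi(0,0)$ for $z\neq0$. Let $\omega$ be integrable and of class $r$.*

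1. *There is a frame $A$ near $0$ with $A$ and $A^{-1}$ bounded. If $r=\infty$, then $A\in C^\infty$.*
2. *Suppose also that there are $m\ge2$ and $b,c>0$ such that, for each small $(z,y)$, some real linear form $\ell$ satisfies*
$$\phi(z+h,y)\ge\phi(z,y)+\ell(h)+c|h|^m\qquad(|h|\le b).\tag{2}$$
*Then $A\in\Lambda^{r+1/m}$ near $0$.*

**Theorem D.** *If $M$ is pseudoconvex with Lipschitz boundary near $p$, then every integrable $\omega\in C^\infty$ has a frame in $C^\infty$ near $p$.*

Theorem D covers smooth connections on transversal intersections of strongly pseudoconvex domains.

The proofs of Theorems A and B replace the homotopy formula by unique continuation. We slice by parallel complex 2-planes and measure the obstruction to triviality on each slice. In Theorem A the obstruction is holomorphic in the parameter and vanishes on an open set. In Theorem B it obeys a Carleman inequality and tends to zero as the slices shrink to points.

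### Conventions

Put $\omega^g=(\bar\partial g+g\omega)g^{-1}$. If $A$ is a frame for $\omega^g$, then $Ag$ is a frame for $\omega$. For smooth data, passing to $\omega^g$ conjugates $\bar\partial\omega-\omega\wedge\omega$ by $g$.

By mollification, the Leibniz rule holds for locally bounded forms with locally bounded $\bar\partial$. In particular, if $A$ is a frame and $A'$ is any continuous solution of (1), then $A'A^{-1}$ is holomorphic.

We use the classical Hardy–Littlewood lemma on Lipschitz domains. It says that if $\sigma>0$ and $|\nabla^kh|\le C_k\operatorname{dist}(\cdot,\partial M)^{\sigma-k}$ near $p$ for all large $k$, then $h\in\Lambda^\sigma$ near $p$.

## 2. Small connections

**Lemma 1.** *Let $K$ be a compact subset of a pseudoconvex domain $V$. There are a neighborhood $G$ of $K$ and constants $\varepsilon_0,C>0$ with the following property. Every integrable $\omega$ on $V$ with $\|\omega\|_\infty\le\varepsilon_0$ has a frame on $G$ with $|A-I|\le C\|\omega\|_\infty$.*

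*Proof.* Choose a smooth strongly pseudoconvex $G$ with $K\subset G\Subset V$. On $G$ there are linear solution operators $S_q$ for $\bar\partial$ on bounded closed $(0,q)$-forms, bounded in the sup norm [Ø]. For a $(0,1)$-form $f$ with $f,\bar\partial f\in L^\infty$, put $Hf=S_1(f-S_2\bar\partial f)$. Then $f=\bar\partial Hf+S_2\bar\partial f$.

Consider the Banach space of matrix functions on $G$ with norm $\|A\|_\infty+\|\bar\partial A\|_\infty$. Its elements are continuous in $G$. Integrability gives
$$\bar\partial(A\omega)=\theta\wedge\omega,\qquad\text{where }\theta=\bar\partial A+A\omega.$$
Hence $A\mapsto H(A\omega)$ has norm $O(\|\omega\|_\infty)$ on this space. Solve $A=I-H(A\omega)$ by a Neumann series. Then $\theta=S_2(\theta\wedge\omega)$, which forces $\theta=0$ when $\omega$ is small. ∎

Put $\|z\|=\max(|z_1|,|z_2|)$ and $R=\{1<\|z\|<3\}$. Let $P$ be the unit ball of $\mathbb C^{n-2}$. The next lemma is in the spirit of Siu's extension theorem for coherent sheaves [S], but it is elementary and produces a frame with bounds.

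**Lemma 2.** *There are $\varepsilon_1,C>0$, depending only on $n$ and the rank, with the following property. Let $P'\subset P$ be a nonempty open ball, and let $\omega$ be integrable on*
$$\big(\{\tfrac12<\|z\|<4\}\times2P\big)\cup\big(\{\|z\|<4\}\times P'\big),$$
*with $\varepsilon:=\|\omega\|_\infty\le\varepsilon_1$. Then $\omega$ has a frame on $R\times P$ with $|A-I|\le C\varepsilon$.*

*Proof.* Let $K_0=\{\|z\|\le3\}$ and $K_j=K_0\cap\{|z_j|\ge1\}$ for $j=1,2$. Lemma 1 gives frames $A_j=I+O(\varepsilon)$ on fixed neighborhoods of $K_j\times\overline P$, for $j=1,2$. It also gives a frame $A_0=I+O(\varepsilon)$ for $z$ in a fixed neighborhood of $K_0$ and $s$ in the concentric ball $P''\subset P'$ of half the radius. The constants do not depend on $P'$, because rescaling $P'$ to unit size does not increase $\|\omega\|_\infty$.

Let $\mathcal W$ be the Banach algebra of matrix Laurent series $\sum c_{jk}z_1^jz_2^k$ with norm
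$$\sum|c_{jk}|\,3^{\max(j,0)+\max(k,0)}.$$
Let $\Pi_{\pm\pm}$ be the contractive projections determined by the signs of $(j,k)$, where $+$ includes zero. Denote their ranges by $\mathcal W_{\pm\pm}$. By Cauchy's estimates, $g_s=(A_1A_2^{-1})(\cdot,s)$ is a holomorphic map $P\to\mathcal W$ with $g_s=I+O(\varepsilon)$.

By a Neumann series, the equation
$$\Pi_{-+}\big((I+u_s)g_s\big)=0\tag{3}$$
has a unique solution $u_s\in\mathcal W_{-+}$. This solution is $O(\varepsilon)$ and holomorphic in $s$. Therefore
$$\mathcal O(s)=\Pi_{--}\big((I+u_s)g_s\big)$$
is holomorphic on $P$.

Let $s\in P''$ and put $h_j=(A_0A_j^{-1})(\cdot,s)$. Then $h_j=I+O(\varepsilon)$ in $\mathcal W$, and $h_1g_s=h_2$. The series $h_1$ has no negative powers of $z_2$, and $h_2$ has no negative powers of $z_1$. Another Neumann series gives $\beta\in\mathcal W_{++}$ with $\Pi_{++}(\beta h_1)=I$. Now $\beta h_1-I\in\mathcal W_{-+}$, and $\beta h_1g_s=\beta h_2$ has no negative powers of $z_1$. Uniqueness in (3) gives $\beta h_1=I+u_s$, and so $\mathcal O(s)=0$.

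By the identity theorem, $\mathcal O=0$ on $P$. Thus $v_s=(I+u_s)g_s$ has no negative powers of $z_1$ for any $s\in P$. So $I+u$ is holomorphic on $K_1^\circ\times P$ and $v$ is holomorphic on $K_2^\circ\times P$, and both are $I+O(\varepsilon)$ there. The frames $(I+u)A_1$ and $vA_2$ agree on the overlap. Since $K_1^\circ\cup K_2^\circ=R$, they define the required frame. ∎

## 3. Proof of Theorem C

**Step 1: a frame on a shell.** For small $a>0$, the hypotheses give $0<a'\le a$ with
$$\{a/2\le\|z\|\le4a\}\times\{|s|\le2a'\}\subset M.$$
The whole polydisc $\{\|z\|\le4a\}$ lies in $M$ over the parameter $(x,y)=(-a'/2,0)$, and hence over a ball around it. Pull back by $(z,s)\mapsto(az,a's)$ and keep the same notation. Then $\varepsilon=\|\omega\|_\infty=O(a)$. For small $a$, Lemma 2 gives a frame $A_R=I+O(\varepsilon)$ on $R\times P$.

The sets $E_s=\{z:\|z\|\le4,\ (z,s)\notin M\}$ are compact and convex, possibly empty. Put $M'=M\cap(\{\|z\|<3\}\times P)$.

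**Step 2: extension to $M'$.** By Lemma 1 and dilation, $\omega$ has frames near every interior point. These frames define a holomorphic vector bundle. By Grauert's Oka principle, this bundle is trivial on every convex open subset of $M'$, so each such subset carries a frame.

Given $(z^0,s^0)\in M'$, choose an open real half-space $H\ni z^0$ in $\mathbb C^2$ whose closure misses $E_{s^0}$. For a small ball $P_0\ni s^0$, the convex set
$$V=(H\cap\{\|z\|<3\})\times P_0$$
lies in $M'$. Let $A_V$ be a frame on $V$. Then $F=A_RA_V^{-1}$ is holomorphic on $(H\cap R)\times P_0$.

We apply Hartogs' argument to $F$. Take a smooth $\chi(z)$ equal to $1$ near $\{\|z\|\le1\}$ and supported in $\{\|z\|<2\}$. Solve $\bar\partial v=-F\bar\partial\chi$ on $H\times P_0$ by the Cauchy transform along the complex lines parallel to $\partial H$. The function $v$ is holomorphic on the connected set $(H\cap\{\|z\|>2\})\times P_0$. It vanishes on the lines that miss $\operatorname{supp}\chi$, so it vanishes on that whole set.

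Consequently $((1-\chi)F-v)A_V$ solves (1) on $V$ and equals $A_R$ where $\|z\|>2$.

A nonempty intersection of two such sets $V$ is convex. It meets $\{\|z\|>2\}$, because an intersection of two half-spaces in $\mathbb R^4$ contains a line through each of its points. So the solutions agree on overlaps, by the identity theorem. We obtain a continuous solution $A$ of (1) on $M'$ that equals $A_R$ where $\|z\|>2$.

**Step 3: bounds.** Let $(z,s)\in M'$ with $\|z\|<5/2$. By convexity, some complex line through $z$ misses $E_s$. Let $\Delta$ be its intersection with $\{\|z\|\le5/2\}$, regarded as a subset of the slice over $s$.

Suppose that $u$ and $\gamma$ are continuous near $\Delta$ in $\mathbb C^n$, and that $|\bar\partial u|\le\gamma$ almost everywhere. Then
$$\max_\Delta|u|\le\max_{\partial\Delta}|u|+C\max_\Delta\gamma,\tag{4}$$
with $C$ independent of $\Delta$. For smooth $u$, this follows by subtracting the Cauchy transform of $\bar\partial u|_\Delta$ and using the maximum principle. The general case follows by mollification.

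Apply (4) with $u=A-I$ and $\gamma=\varepsilon|A|$. For small $\varepsilon$ we get $|A-I|\le C\varepsilon\le\frac12$ on $M'$. Thus $A$ is a frame, and $A^{\pm1}$ are bounded.

If $\omega\in C^\infty$, then $A$ is smooth in $M'$ by ellipticity, and
$$|\bar\partial\partial^\alpha A|\le\varepsilon|\partial^\alpha A|+C_\alpha\sum_{|\beta|<|\alpha|}|\partial^\beta A|.$$
For $|s|\le\frac12$, the sets $\partial\Delta$ lie in a fixed compact subset of $M'$. So (4) and induction on $|\alpha|$ bound every derivative of $A$ near $0$. This proves part 1.

**Step 4: the gain.**

**Lemma 3.** *Assume that (2) holds near a boundary point $p$. Let $u$ be continuous in $M$ near $p$, with $\bar\partial u$ of class $r<\infty$. Then $u\in\Lambda^{r+1/m}$ near $p$.*

*Proof.* Write $\Lambda^0=B^0_{\infty,\infty}\supset L^\infty$. Extend $\bar\partial u$, restricted to a neighborhood of $p$ in $M$, to a compactly supported form $f=\sum f_j\,d\bar\zeta_j\in\Lambda^r(\mathbb C^n)$. The form $f$ need not be closed. Let $v\in\Lambda^{r+1}_{\rm loc}(\mathbb C^n)$ solve $\Delta v=4\sum\partial f_j/\partial\zeta_j$.

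Then $h=u-v$ is harmonic in $M$ near $p$. The coefficients of $\bar\partial h=f-\bar\partial v$ are harmonic there, and they are restrictions of elements of $\Lambda^r(\mathbb C^n)$.

The function $\delta=\phi-x$ is comparable to the distance to $\partial M$. For a radial mollifier $\chi_t$ and $k>r$, we have $\|F*\nabla^k\chi_t\|_\infty\le Ct^{r-k}\|F\|_{\Lambda^r}$. Taking $t$ to be a small multiple of $\delta$ and using the mean value property gives
$$|\nabla^k\bar\partial h|\le C_k\delta^{r-k}\qquad(k>r).$$

Fix $\zeta=(z,s)\in M$ close to $p$. Choose a unit vector $e\in\mathbb C^2$ such that the form $\ell$ in (2) vanishes on $\mathbb Ce$. Then
$$\delta(z+\tau e,s)\ge\delta(\zeta)+c|\tau|^m\qquad(\tau\in\mathbb C,\ |\tau|\le b).$$
After decreasing $b$, these discs lie in the region where the preceding estimate holds. Their boundary circles lie in a fixed compact subset of that region. For $k>r+1$, the Cauchy–Pompeiu formula gives
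$$|\nabla^kh(\zeta)|\le C_k+C_k\int_0^b(\delta(\zeta)+ct^m)^{r-k}\,dt\le C_k'\,\delta(\zeta)^{r+1/m-k}.$$
The Hardy–Littlewood lemma completes the proof. ∎

Since $\bar\partial A=-A\omega$ is bounded, Lemma 3 gives $A\in\Lambda^{1/m}$ near $0$. If $0<r<\infty$ and $A\in\Lambda^\sigma$, then $A\omega\in\Lambda^{\min(\sigma,r)}$, and so $A\in\Lambda^{\min(\sigma,r)+1/m}$. Finitely many repetitions prove part 2. ∎

## 4. Proof of Theorem A

Choose coordinates with $p=0$ and with defining function $\rho=\operatorname{Re}\zeta_n+O(|\zeta|^2)$. When the Levi form has a negative eigenvalue, holomorphic functions on $M$ near $0$ extend across $0$, by Levi's theorem.

**Part 1.** Take the $z$-plane to be a complex tangent 2-plane on which the Levi form is $-|z|^2$. Add a holomorphic quadratic polynomial in $z$ to $\zeta_n$ so that $M=\{x<\phi(z,y)\}$ with
$$\phi(z,0)=|z|^2+o(|z|^2).$$
The real Hessian of $\phi$ in $z$ is then uniformly positive near $0$. Theorem C applies with $m=2$.

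**Part 2.** For large $C$, the function $q=C|\zeta|^2-\zeta_n$ satisfies $\operatorname{Re}q\ge|\zeta|^2+|\rho|$ on $M$ near $0$. Put $u=q^{r+1/2+i}$. Since $\bar\partial q=C\sum\zeta_j\,d\bar\zeta_j$ and $|\zeta|\le|q|^{1/2}$, we have
$$|\nabla^k\bar\partial u|\le C_k|q|^{r-k}\qquad(k\ge0).$$
So $\omega=-(\bar\partial u)I$ is integrable and of class $r$.

Every frame for $\omega$ has the form $Fe^u$ with $F$ holomorphic, and $F^{\pm1}$ extend across $0$. A frame in $\Lambda^\sigma$ would therefore give $u\in\Lambda^\sigma$. On the inner normal, $u(0,\dots,0,-t)=(t+Ct^2)^{r+1/2+i}$. This function is not in $\Lambda^\sigma$ for any $\sigma>r+1/2$.

**Part 3.** Arrange that the Levi form is $-|\zeta_1|^2+\sum_{1<j<n}|\zeta_j|^2$. Replace $\rho$ by $\rho+C\rho^2$ with $C$ large, and absorb the holomorphic quadratic terms into $\zeta_n$. Then
$$\rho=\operatorname{Re}\zeta_n+\mathcal L(\zeta)+o(|\zeta|^2),$$
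where $\mathcal L$ is Hermitian and $\mathcal L+2|\zeta_1|^2$ is positive definite. Hence $q=2|\zeta_1|^2-\zeta_n$ has positive real part on $M$ near $0$.

Let $\Psi(q)=\exp(-q^{-1/2})$. The form $f=\Psi'(q)\,d\bar\zeta_1$ is $\bar\partial$-closed and smooth up to the boundary. So $\omega=fI$ is integrable.

Suppose $\omega$ has a frame $A$ near $0$. After shrinking to a simply connected set, a constant multiple $u$ of $\log\det A$ solves $\bar\partial u=f$. Then $\Psi(q)-2\zeta_1u$ is holomorphic, so it extends across $0$. On the inner normal it equals $\exp(-t^{-1/2})$, which is not real analytic at $t=0$. This is a contradiction. ∎

## 5. Proof of Theorem D

We combine the rapid iteration of [GW] with Dufresnoy's use of Hörmander's estimates on shrinking neighborhoods [Du].

Take $p=0$ and write $M=\{x<\phi\}$ near $0$, with $\phi$ a Lipschitz function of the other real coordinates. Extend $\omega$ smoothly across the boundary. Then $F=\bar\partial\omega-\omega\wedge\omega$ vanishes to infinite order on $\overline M$.

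We may assume that $\omega$ vanishes to infinite order at $0$. Indeed, suppose its lowest Taylor term has degree $j$. That term is $\bar\partial$-closed, so it equals $\bar\partial v$ for a homogeneous polynomial matrix $v$ of degree $j+1$. Passing to $\omega^{I-v}$ removes it. Induction and Borel's lemma give the claim.

For small $t_0>0$, put $t_k=2^{-k}t_0$ and
$$V_k=\{x<\phi+t_k\}\cap\{|\zeta|<t_0+t_k\},\qquad
\|f\|_{l,k}=\sum_{|\alpha|\le l}\frac{t_k^{|\alpha|}}{\alpha!}\sup_{V_k}|\partial^\alpha f|.$$
The sets $V_k$ are pseudoconvex, and $\operatorname{dist}(V_{k+1},\mathbb C^n\setminus V_k)\ge ct_k$. Also $\|F\|_{l,k}\le C_{l,j}t_k^j$ for all $l$ and $j$. These constants do not depend on $t_0$.

Set $\omega_0=\omega$ and $G_0=I$. Given $\omega_k$ on $V_k$, let $\beta_k$ be the $L^2$-minimal solution of $\bar\partial\beta_k=\bar\partial\omega_k$. Let $u_k$ be the minimal solution of $\bar\partial u_k=\omega_k-\beta_k$. Minimality implies that the formal adjoint of $\bar\partial$ annihilates $\beta_k$. Hörmander's $L^2$ estimate [Hö] and interior elliptic estimates on balls of radius $ct_k$ give
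$$\|u_k\|_{l,k+1}\le C_lt_k^{-n}\|\omega_k\|_{l,k},\qquad
\|\beta_k\|_{l,k+1}\le C_lt_k^{-n}\|\bar\partial\omega_k\|_{l,k}.\tag{5}$$
On $V_{k+1}$ put $G_{k+1}=(I-u_k)G_k$ and $\omega_{k+1}=\omega^{G_{k+1}}$. Then
$$\omega_{k+1}=(\beta_k-u_k\omega_k)(I-u_k)^{-1},\qquad
\bar\partial\omega_k=\omega_k\wedge\omega_k+G_kFG_k^{-1}.\tag{6}$$

**Uniform convergence.** Let $d_k=\|\omega_k\|_{0,k}$. As long as $\sum_{j\le k}\|u_j\|_{0,j+1}\le\frac12$, we have $|G_k^{\pm1}|\le2$ and
$$d_{k+1}\le Ct_k^{-n}\big(d_k^2+\|F\|_{0,k}\big).\tag{7}$$
For small $t_0$, flatness at $0$ gives $d_0\le t_0^{n+1}$. By induction, (5) and (7) give $d_k\le t_k^{n+1}$ and $\|u_k\|_{0,k+1}\le Ct_k$ for all $k$. So the iteration is well defined.

Fix $t_0$. Write $O(t_k^\infty)$ for a sequence that is $O(t_k^j)$ for every $j$. By (7), $d_k=O(t_k^j)$ implies $d_k=O(t_k^{2j-n})$. Hence $d_k=O(t_k^\infty)$.

**Derivatives.** Suppose that $\|\omega_k\|_{l-1,k}=O(t_k^\infty)$ for some $l\ge1$. Then $\|u_k\|_{l-1,k+1}=O(t_k^\infty)$, and $\|G_k^{\pm1}\|_{l-1,k}$ is bounded. Put $X_k=\|\omega_k\|_{l,k}$ and $Y_k=\|G_k\|_{l,k}$. In each term of the Leibniz formula, at most one factor carries $l$ derivatives. So (5) and (6) give
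$$X_{k+1}\le O(t_k^\infty)(X_k+Y_k),\qquad Y_{k+1}\le C(Y_k+t_k^{-n}X_k).$$
It follows that $Y_k+t_k^{-n}X_k$ grows at most geometrically. The first inequality then gives $X_k=O(t_k^\infty)$.

By induction on $l$, all derivatives of $u_k$ and $\omega_k$ are $O(t_k^\infty)$. Thus $G_k$ converges with all derivatives on $\overline M\cap\{|\zeta|<t_0\}$ to an invertible $A$. Since $\bar\partial G_k+G_k\omega=\omega_kG_k\to0$, the limit $A$ is a frame. ∎

## 6. Proof of Theorem B

### 6.1. Slicing by three-spheres

Choose coordinates $(z,w)\in\mathbb C^2\times\mathbb C$, with $w=x+iy$, centered at the given point and such that
$$S=\{x=\phi_0(z,y)\},\qquad\phi_0=|z|^2+y^2+O(|(z,y)|^3).$$
Replace $w$ by $w+\eta z_1$, where $\eta$ is small and real. Then $S=\{x=\phi(z,y)\}$, where
$$\phi=\eta\operatorname{Re}z_1+\phi_0(z,y-\eta\operatorname{Im}z_1)$$
is strongly convex near $0$. Let $c(y)$ be the minimum point of $\phi(\cdot,y)$, and let $\mu(y)$ be the minimum value. Both are smooth in $(y,\eta)$, and $\mu$ is convex in $y$. If $\eta\ne0$, then $\mu(0)<0$.

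Put $\lambda=(t,y,\eta)$. By Taylor's formula,
$$Q_\lambda(Z)=t^{-2}\big(\phi(c(y)+tZ,y)-\mu(y)\big)$$
is smooth for $|Z|<2$ and $\lambda$ near $0$, including $t=0$. Moreover $Q_0=|Z|^2$. So the sets $B_\lambda=\{Q_\lambda<1\}$ form a smooth family of strongly convex domains.

Let $\Sigma\subset\mathbb C^2$ be the unit sphere, with coordinates $\xi$. Put $\bar L=\xi_2\partial_{\bar\xi_1}-\xi_1\partial_{\bar\xi_2}$, and let $L$ be its conjugate. Gray's stability theorem, applied along rays in $\lambda$, gives a smooth family of contact diffeomorphisms $Z_\lambda:\Sigma\to\partial B_\lambda$ with $Z_0=\mathrm{id}$. The pullback of $T^{0,1}\partial B_\lambda$ is spanned by
$$\bar L_\lambda=\bar L+\psi_\lambda L,\qquad\psi_0=0.$$

Below, a *smooth family* is a smooth function of $(\xi,\lambda)$ for $\lambda$ in a full neighborhood of $0$. For example, $\psi_\lambda$ is a smooth family. Constants are uniform in $\lambda$, and $o(1)$ refers to $\lambda\to0$.

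### 6.2. Analysis on the sphere

We use the perturbative setting of Burns and Epstein [BE]. Decompose $L^2(\Sigma)=\bigoplus\mathcal H^{p,q}$ into spherical harmonics of bidegree $(p,q)$. The operator $\mathcal M=(1-\Delta_\Sigma)^{1/2}$ acts on $\mathcal H^{p,q}$ by $1+p+q$. The norm of the Sobolev space $H^s$ is $\|u\|_s=\|\mathcal M^su\|_{L^2}$.

The field $\bar L$ annihilates $\mathcal H^{p,0}$, and $L$ annihilates $\mathcal H^{0,q}$. In all other cases the maps
$$\bar L:\mathcal H^{p,q}\to\mathcal H^{p+1,q-1},\qquad L:\mathcal H^{p,q}\to\mathcal H^{p-1,q+1}$$
are unitary maps multiplied by $\sqrt{q(p+1)}$ and $\sqrt{p(q+1)}$, respectively [F].

Let $\Pi_+$ and $\Pi_-$ be the orthogonal projections onto $\ker\bar L$ and $\ker L$. Let $T$ be the partial inverse of $\bar L$, so that
$$\bar LT=1-\Pi_-,\qquad T\bar L=1-\Pi_+,\qquad T\Pi_-=\Pi_+T=0.$$
The formulas above show that $T$, $LT$ and $TL$ commute with $\mathcal M$ and are bounded on every $H^s$.

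**Lemma 4.** *Let $b_\lambda$ be a smooth family of square matrices with $b_0=0$. For small $\lambda$, each smooth matrix $h$ with $\bar Lh=0$ determines a smooth matrix $k_\lambda$ such that*
$$\Pi_+k_\lambda=h,\qquad\bar L_\lambda k_\lambda+k_\lambda b_\lambda\in\ker L.$$
*The $k_\lambda$ form a smooth family. If $h=I$, then $k_\lambda=I$ whenever $b_\lambda=0$.*

*Proof.* The operator
$$\mathcal K_\lambda v=v+(1-\Pi_-)\big(\psi_\lambda LTv+(Tv)b_\lambda\big)$$
is invertible on $L^2$ for small $\lambda$. Conjugating a smooth multiplication operator by $\mathcal M^s$ changes it by an operator of order $-1$. Hence $\mathcal M^s\mathcal K_\lambda\mathcal M^{-s}-\mathcal K_\lambda$ is compact on $L^2$. So, for the same $\lambda$ and every $s\ge0$, the operator $\mathcal K_\lambda$ is Fredholm of index zero on $H^s$. It is injective, and therefore invertible. It depends smoothly on $\lambda$ in operator norm, and so does its inverse.

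Put $v=-\mathcal K_\lambda^{-1}(1-\Pi_-)(\psi_\lambda Lh+hb_\lambda)$. Then $\Pi_-v=0$, so $\bar LTv=v$. The matrix $k_\lambda=h+Tv$ has the stated properties. ∎

The next lemma is a form of the stability of embedded CR structures on $\Sigma$; compare Lempert [L].

**Lemma 5.** *For small $\lambda$, if $k\in C^\infty(\Sigma)$ and $\bar L_\lambda k\in\ker L$, then $\bar L_\lambda k=0$.*

*Proof.* Put $e=\bar L_\lambda k$. There is $u\in L^2$ with
$$\bar L_\lambda u=e,\qquad\|u\|_0\le C\|e\|_0,\tag{8}$$
where $C$ is independent of $\lambda$. This comes from Henkin's formula ([He]; see also [CS, Ch. 11]). On the boundary of a strongly convex domain $\{Q<1\}\subset\mathbb C^2$, that formula solves $\bar\partial_bu=\alpha$ for exact $\alpha$ by integrating $\alpha\wedge dZ_1'\wedge dZ_2'$ against a constant multiple of
$$\frac{Q_{Z_1}(Z')Q_{Z_2}(Z)-Q_{Z_2}(Z')Q_{Z_1}(Z)}{\Gamma(Z',Z)\,\Gamma(Z,Z')},\qquad
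\Gamma(Z',Z)=\sum_jQ_{Z_j}(Z')(Z_j'-Z_j).$$
Uniformly in our family, $|\Gamma(Z,Z')|\asymp|\Gamma(Z',Z)|\asymp|\operatorname{Im}\Gamma(Z',Z)|+|Z-Z'|^2$. The kernel is therefore $O(|\Gamma|^{-3/2})$, and its $L^1$ norm in either variable is uniformly bounded. Schur's test gives (8).

Define a Hilbert space $X\subset L^2$ by
$$\|u\|_X^2=\sum_{p,q}\big(1+\max(q-p,0)\big)^2\|u_{p,q}\|_0^2.$$
The weight depends only on the Fourier mode $p-q$ of the circle action $\xi\mapsto e^{i\theta}\xi$. Shifting the mode by $j$ changes the weight by a factor of at most $1+|j|$. Hence $T$ and $TL$ are bounded on $X$. Expanding a function $\psi$ in Fourier modes also gives $\|\psi u\|_X\le C\|\psi\|_{C^3}\|u\|_X$. Therefore the operator
$$R_\lambda u:=T(\psi_\lambda Lu)=TL(\psi_\lambda u)-T\big((L\psi_\lambda)u\big)\tag{9}$$
has norm $o(1)$ on $X$. It also has norm $o(1)$ on $L^2$ and on $H^{-1/2}$.

Apply $T$ to the equation in (8). Since $Te=0$, we get $(1+R_\lambda)u=\Pi_+u$. Now $\|\Pi_+u\|_X\le\|u\|_0$, and $1+R_\lambda$ is invertible on both $X$ and $L^2$. So $u\in X$ and $\|u\|_X\le2\|u\|_0$.

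Finally, $\Pi_-L$ vanishes except on the spaces $\mathcal H^{1,q}$, where its norm is $\sqrt{q+1}$. So it is bounded from $X$ to $L^2$. Since $\Pi_-\bar L=0$,
$$\|e\|_0=\big\|\Pi_-L(\psi_\lambda u)-\Pi_-\big((L\psi_\lambda)u\big)\big\|_0\le o(1)\|u\|_X\le o(1)\|e\|_0.$$
Thus $e=0$ for small $\lambda$. ∎

We now measure the obstruction to solving $\bar L_\lambda u=f$. For a 1-form $\vartheta$ on $\Sigma$ with $\vartheta(\bar L_\lambda)=1$, write
$$\vartheta\wedge Z_\lambda^*(dZ_1\wedge dZ_2)=J_\lambda\,d\sigma,$$
where $d\sigma$ is the standard volume form. The smooth family $J_\lambda$ does not depend on $\vartheta$. By $SU(2)$-invariance, $J_0$ is a nonzero constant. Define
$$N_\lambda(f)=\sup\Big|\int_\Sigma(k\circ Z_\lambda)\,f\,J_\lambda\,d\sigma\Big|,$$
where the supremum is over holomorphic $k\in C^\infty(\overline{B_\lambda})$ with $\|k\|_{L^2(B_\lambda)}\le1$. For a matrix $f$, take the $\ell^2$ norm over its entries.

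**Lemma 6.** *For small $\lambda$, we have $N_\lambda(f)\le C\|f\|_{1/2}$ for all smooth $f$, and $\|e\|_{1/2}\le CN_\lambda(e)$ for all smooth $e\in\ker L$.*

*Proof.* For harmonic $k$, the standard estimate for the Dirichlet problem gives
$$\|k\|_{L^2(B_\lambda)}\asymp\|k\circ Z_\lambda\|_{-1/2},$$
uniformly in a smooth compact family of domains. This proves the first inequality.

For the second we may take $e$ scalar. Put $h=\overline{\mathcal Me}$. Then
$$\bar Lh=0,\qquad\|h\|_{-1/2}=\|e\|_{1/2},\qquad\int_\Sigma he\,d\sigma=\|e\|_{1/2}^2.$$
Lemma 4 with $b_\lambda=0$, followed by Lemma 5, gives a smooth $k$ with $\Pi_+k=h$ and $\bar L_\lambda k=0$. Applying $T$ gives $(1+R_\lambda)k=h$. So $\|k-h\|_{-1/2}\le o(1)\|e\|_{1/2}$, and
$$\Big|\int_\Sigma keJ_\lambda\,d\sigma\Big|\ge\big(|J_0|-o(1)\big)\|e\|_{1/2}^2.$$
By the Hartogs–Bochner theorem, $k\circ Z_\lambda^{-1}$ extends holomorphically to $B_\lambda$, smoothly up to the boundary. The extension has $L^2$ norm at most $C\|e\|_{1/2}$. The second inequality follows. ∎

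### 6.3. A gauge on the slices

Take $\epsilon>0$ and $\eta\neq0$ small. Within the coordinate neighborhood put
$$D=\{\phi(z,y)<x<\epsilon\},\qquad\Omega=\{w:\mu(y)<x<\epsilon\},\qquad S^*=S\cap\{w\in\Omega\}.$$
The domain $D$ is bounded and convex, and $0\in S^*$.

For $w\in\Omega$ set $t=\sqrt{x-\mu(y)}$. The slice of $D$ over $w$ is $D_w=c(y)+tB_\lambda$. The formula $z=c(y)+tZ_\lambda(\xi)$ identifies $S^*$ with $\Sigma\times\Omega$. All the parameters $\lambda$ that occur tend uniformly to $0$ with $(\epsilon,\eta)$. We fix $\epsilon$ and $\eta$ so that $t<1$ and all smallness conditions on $\lambda$ in this section hold.

The bundle $T^{0,1}S^*$ is spanned by $\bar L_\lambda$, which is tangent to the slices, and by
$$\overline W=\partial_{\bar w}+\frac{1-i\phi_y}{2\sum_j|\phi_{z_j}|^2}\sum_j\phi_{z_j}\partial_{\bar z_j}.$$
The matrices $b_\lambda=\omega(\bar L_\lambda)$ form a smooth family that vanishes at $t=0$. Apply Lemma 4 with $h=I$, and call the result $g$. Then $g=I+t\gamma$ for a smooth family $\gamma$, and $e=\bar L_\lambda g+gb_\lambda$ lies in $\ker L$. Put
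$$f=\omega^g(\bar L_\lambda)=eg^{-1},\qquad a=\omega^g(\overline W),\qquad N(w)=N_\lambda(f).$$

We claim that $ta$ is a smooth family. Since $\phi_{z_j}=t\,\partial Q_\lambda/\partial Z_j$, the coefficients of $t\overline W$ are smooth families. So is $t\,\omega(\overline W)$. With $Z=(z-c(y))/t$, the functions $\overline Wy$, $t\overline Wt$, $t^2\overline WZ$ and $t^2\overline W\bar Z$ are also smooth families. Hence so is
$$t\overline Wg=(t\overline Wt)\gamma+t^2\overline W\gamma.$$
This proves the claim.

We have $\|f-e\|_{1/2}\le o(1)\|e\|_{1/2}$. So Lemma 6 gives $\|f\|_{1/2}\le CN$. Also, $f$ is a smooth family that vanishes at $t=0$. Using Lemma 6 again, together with the claim, we obtain
$$N\le Ct,\qquad N_\lambda(af-fa)\le Ct^{-1}N.\tag{10}$$

### 6.4. A Carleman estimate

We show that $N\equiv0$. The estimate we use is dual to Hörmander's. It is related to Berndtsson's positivity theorem for bundles of Bergman spaces [B].

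Choose a 1-form $\vartheta$ on $S^*$ with $\vartheta(\bar L_\lambda)=1$ and $\vartheta(\overline W)=0$. Write $dz=dz_1\wedge dz_2$. By the Riesz representation theorem, there are matrices $F$ and $G$ on $D$, antiholomorphic in $z$, such that
$$\int_{\partial D_w}kf\,\vartheta\wedge dz=\int_{D_w}kF\,dV,\qquad
\int_{\partial D_w}k(af-fa)\,\vartheta\wedge dz=\int_{D_w}kG\,dV$$
for all holomorphic $k\in C^\infty(\overline{D_w})$. They are jointly measurable, as one sees by expanding in the orthonormalized monomials of $D_w$, which depend continuously on $w$.

Under $z=c+tZ$, both $dz$ and the $L^2$ norm of $k$ scale by $t^2$. So (10) gives
$$\|F(\cdot,w)\|_{L^2(D_w)}=N(w),\qquad\|G(\cdot,w)\|_{L^2(D_w)}\le Ct^{-1}N(w).\tag{11}$$

The form $\theta=f\vartheta+a\,d\bar w$ represents $\omega^g$. Integrability says that $(d\theta-\theta\wedge\theta)\wedge dz\wedge dw=0$. Moreover,
$$\theta\wedge\theta=(af-fa)\,d\bar w\wedge\vartheta.$$
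Let $\chi\in C_c^\infty(\Omega)$ be real, and let $u$ be smooth near $\overline D$ and holomorphic in $z$. Apply Stokes' theorem on $S^*$ to $\chi u\,\theta\wedge dz\wedge dw$, and integrate over the slices first. The result is
$$\int_D\big((\chi u)_{\bar w}F+\chi uG\big)\,dV=0.\tag{12}$$
This identity extends to every $u\in L^2(D)$ that is holomorphic in $z$ and has $u_{\bar w}\in L^2(D)$. Indeed, $D$ is convex, so dilation about an interior point followed by mollification approximates $u$ and $u_{\bar w}$ in $L^2$. Both operations preserve holomorphy in $z$.

For $\tau,K>0$ put $\Phi=-\tau x-Kt$. Since $t=\sqrt{x-\mu(y)}$ is concave, $\Phi$ is bounded and convex on $\Omega$, and
$$\Phi_{w\bar w}\ge\tfrac14\Phi_{xx}=\frac K{16t^3}\ge\frac K{16t^2}.\tag{13}$$

Fix one matrix entry of $F$ and the corresponding entry of $G$, and denote them by the same letters. Put
$$h=\chi\Phi_{w\bar w}e^\Phi\overline F,\qquad\mathcal I=\int_D\chi^2\Phi_{w\bar w}|F|^2e^\Phi.$$
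The function $h\in L^2(D)$ is holomorphic in $z$, so $h\,d\bar w$ is $\bar\partial$-closed.

On a pseudoconvex domain with a smooth strictly plurisubharmonic weight $\varphi$, Hörmander's theorem [Hö, De] solves $\bar\partial u=\alpha$ for closed $\alpha$, with
$$\int|u|^2e^{-\varphi}\le\int|\alpha|^2_{i\partial\bar\partial\varphi}\,e^{-\varphi}.$$
Apply this on $D$ with $\varphi=\Phi+|z|^2$. We get $u$ such that
$$\bar\partial u=h\,d\bar w,\qquad\int_D|u|^2e^{-\Phi}\le C\mathcal I.$$
By (12), $\mathcal I=-\int_Du\,(\chi_{\bar w}F+\chi G)$. The Cauchy–Schwarz inequality then gives $\mathcal I\le C\int_D|\chi_{\bar w}F+\chi G|^2e^\Phi$. Summing over the entries and using (11), we obtain
$$\int_\Omega\chi^2\Phi_{w\bar w}N^2e^\Phi\le C\int_\Omega\big(|\chi_{\bar w}|^2+t^{-2}\chi^2\big)N^2e^\Phi,$$
where $C$ does not depend on $\tau$, $K$ or $\chi$. By (13), we may fix $K$ so large that
$$\int_\Omega\chi^2N^2e^\Phi\le\int_\Omega|\chi_{\bar w}|^2N^2e^\Phi\tag{14}$$
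for all $\tau>0$ and all real $\chi\in C_c^\infty(\Omega)$.

Next we remove the support condition at $t=0$. Let $0<x_0<x_1<\epsilon$. Choose a smooth $\chi_0(x)$ equal to $1$ for $x\le x_1$ and to $0$ near $\epsilon$. Choose a smooth $\kappa:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\kappa_j=\kappa(j^{-1}\log(1/t))$.

We have $|\partial_{\bar w}\kappa_j|\le C/(jt^2)$ and $dx\,dy=2t\,dt\,dy$. Since $N\le Ct$ by (10),
$$\int_\Omega|\partial_{\bar w}\kappa_j|^2N^2\le\frac C{j^2}\int_{e^{-2j}}^{e^{-j}}\frac{dt}t=\frac Cj.$$
Insert $\chi=\chi_0\kappa_j$ in (14), and let $j\to\infty$ with $\tau$ fixed. Since $\Phi$ is bounded, (14) holds for $\chi=\chi_0$. Consequently
$$\int_{\Omega\cap\{x<x_0\}}N^2\le C'e^{-\tau(x_1-x_0)},$$
with $C'$ independent of $\tau$. Letting $\tau\to\infty$ and then $x_0\to\epsilon$ gives $N=0$ almost everywhere. Since $\|f\|_{1/2}\le CN$ and $f$ is smooth, $f=0$ on $S^*$.

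### 6.5. Conclusion

We now have $\omega^g=a\,d\bar w$ on $S^*$, and integrability reduces to $\bar L_\lambda a=0$. So $a$ is a CR function on each $\partial D_w$. By the Hartogs–Bochner theorem it extends holomorphically to each $D_w$. The extension $\tilde a$ solves a Dirichlet problem with smoothly varying domain and data. It is therefore jointly smooth on $\overline D$ near $0$.

The form $\tilde a\,d\bar w$ is integrable on the convex domain $D$. Theorem D gives a frame $A_1$ for it near $0$, smooth up to $S$. Then $A=(A_1|_S)\,g$ is smooth and invertible near $0$ in $S$, and $\bar\partial_bA+A\omega=0$. ∎
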